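\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\D}{\mathsf{D}}
\newcommand{\Ga}{\mathsf{G}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Trh}{\operatorname{Tr}^\hbar}
\newcommand{\Op}{\operatorname{Op}^T_\hbar}
\newcommand{\Hu}{\tilde W_\hbar}

\begin{document}

\title[Quantum stability of monotone galaxy models]{Stability of monotone galaxy models for the gravitational Hartree and $N$-body Schr\"odinger equations}
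\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Lemou, M\'ehats and Rapha\"el proved that steady states of the gravitational Vlasov--Poisson equation which decrease with the particle energy are orbitally stable. We establish the quantum version of this theorem. For small $\hbar$, every monotone steady state of the gravitational Hartree equation with a regular profile is spherically symmetric and orbitally stable, with constants independent of $\hbar$. Without regularity the statement is false: every classical monotone model is a limit of uniformly stable monotone quantum states, and also a limit of exponentially unstable ones. Finally, we prove that every monotone model persists under the $N$-body Schr\"odinger flow with the exact Newtonian interaction up to times $e^{cN/\hbar}$, for instance for product initial data with $N\gg\hbar^{-6}$.
\end{abstract}

\maketitle

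\section{Introduction}

\subsection{Background}
A collisionless galaxy is modelled by the gravitational Vlasov--Poisson equation
\begin{equation}\label{VP}
\partial_tf+p\cdot\nabla_qf+\nabla U_f\cdot\nabla_pf=0,\qquad U_f=\tfrac1{|x|}*\rho_f,\quad\rho_f=\int_{\R^3}f\,dp.
\end{equation}
Its flow conserves the Casimir functionals $\int\beta(f)$ and the energy
\[
\E(f)=\T(f)-\tfrac12\|U_f\|_*^2,\qquad\T(f)=\int_{\R^6}\tfrac{|p|^2}2f,\qquad\|V\|_*^2=\frac1{4\pi}\int_{\R^3}|\nabla V|^2.
\]
We write $H_W=\frac{|p|^2}2-W(q)$, and a superscript $z\in\R^3$ denotes translation in space. A \emph{profile} is a non-increasing function $F:\R\to[0,\infty)$ that vanishes on $[e_0,\infty)$ for some $e_0<0$. A \emph{monotone model} is a steady state
\[
\Q=F(H_U)\not\equiv0,\qquad U=U_\Q\in C_0(\R^3),
\]
where $F$ is a profile. Examples are the King model $F(e)=(\exp(e_0-e)-1)_+$ and the polytropes $F(e)=(e_0-e)_+^k$, $0\le k<\frac72$.

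Following the linear theory of Antonov, it was conjectured that decreasing models are nonlinearly stable. Guo and Rein \cite{GR1} proved this for free energy minimizers. The King model was treated under radial perturbations in \cite{GR2,GL}. The conjecture was settled by the next theorem, which was later made quantitative in \cite{Lemou}.

\begin{theorem}[Lemou--M\'ehats--Rapha\"el \cite{LMR}]\label{thm:LMR}
Let $\Q$ be a monotone model whose profile is continuous, and $C^1$ with $F'<0$ on $(-\infty,e_0)$. Then $\Q$ is stable for \eqref{VP} in $L^1((1+|p|^2)dqdp)$, up to translations, under uniformly bounded perturbations.
\end{theorem}

In quantum mechanics, \eqref{VP} is replaced by the gravitational Hartree equation
\begin{equation}\label{H}
i\hbar\partial_t\gamma=[\hat H_{U_\gamma},\gamma],\qquad\hat H_W=-\tfrac{\hbar^2}2\Delta-W,\qquad U_\gamma=\tfrac1{|x|}*\rho_\gamma.
\end{equation}
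Here $h=(2\pi\hbar)^3$ and $\rho_\gamma(x)=h\gamma(x,x)$. We put $\Trh=h\Tr$ and $\|\gamma\|_r=(\Trh|\gamma|^r)^{1/r}$, and $\|\gamma\|$ is the operator norm. The energy space $\X$ consists of the self-adjoint operators on $L^2(\R^3)$ with
\[
\|\gamma\|_\X=\|\Lambda\gamma\Lambda\|_1<\infty,\qquad\Lambda=(1-\hbar^2\Delta)^{1/2}.
\]
A \emph{state} is a non-negative element of $\X$. Each state launches a unique solution $\gamma\in C(\R;\X)$, which conserves the eigenvalues of $\gamma$ and the energy $\E(\gamma)=\T(\gamma)-\frac12\|U_\gamma\|_*^2$, where $\T(\gamma)=\Trh(-\frac{\hbar^2}2\Delta\gamma)$; see \cite{BDF,Chadam}. A \emph{monotone steady state} is a non-zero state
\begin{equation}\label{ss}
\Q_\hbar=F(\hat H_{U_\hbar}),\qquad U_\hbar=U_{\Q_\hbar},
\end{equation}
where $F$ is a profile.

\begin{theorem}[Aki--Dolbeault--Sparber \cite{ADS}, Choi--Hong--Seok \cite{CHS}]
Let $\beta$ satisfy \textup{(A1)--(A4)} of \cite{CHS}, for example $\beta(s)=s^m$ with $\frac53<m\le3$. For small $\hbar$, the free energy $\E(\gamma)+\Trh\beta(\gamma)$ has minimizers at fixed mass. They are monotone steady states and form an orbitally stable set. As $\hbar\to0$ they converge, up to subsequences and translations, to a classical minimizer.
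\end{theorem}

Among the polytropes, this covers $\frac12\le k<\frac32$. Choi, Hong and Seok point out that it does not give the stability of an individual state, and that the approach of \cite{LMR} had not been carried over to \eqref{H}.

The other related results known to us concern different situations. Ch\'avez Nambo and Sarbach \cite{CS} prove the stability of sets of $\ell$-boson stars within a symmetry class. The semi-classical limit from \eqref{H} to \eqref{VP} is known on bounded time intervals \cite{LP,LSa}. Estimates uniform in $\hbar$ and in time are available near homogeneous equilibria \cite{LS2,Smith}. For $N$ quantum particles, mean-field estimates such as \cite{GMP} deteriorate exponentially in time. For $N$ classical particles with a smooth interaction, Caglioti and Rousset \cite{CR} showed that certain stable equilibria persist up to times $N^{1/8}$.

\subsection{Main results}
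We ask whether Theorem \ref{thm:LMR} survives quantization. Call \eqref{ss} \emph{$K$-regular} if
\[
\Trh\Q_\hbar\le K,\qquad\|\Q_\hbar\|\le K,\qquad e_0\le-\tfrac1K,
\]
and $F$ is Lipschitz with $F'$ of total variation at most $K$. Note that $F$ may be changed freely below $-\|U_\hbar\|_{L^\infty}$.

To measure the distance to such a state, add $(-\|U_\hbar\|_{L^\infty}-e)_+$ to $F(e)$, and then put
\begin{equation}\label{beta}
G(e)=\int_e^\infty F,\qquad\beta(\nu)=\sup_{e\in\R}\{-\nu e-G(e)\}\quad(\nu\ge0).
\end{equation}
The \emph{relative free energy} of a state $\gamma$ is
\[
d(\gamma)=\Trh\big(\hat H_{U_\hbar}(\gamma-\Q_\hbar)\big)+\Trh\big(\beta(\gamma)-\beta(\Q_\hbar)\big).
\]

\begin{theorem}[Stability of monotone quantum states]\label{thm1}
For every $K\geq1$ there are $\hbar_0,\delta_0,C>0$ such that the following hold for all $\hbar\le\hbar_0$ and all $K$-regular monotone steady states $\Q_\hbar$.
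\begin{enumerate}[$(i)$]
\item (Symmetry) After a translation, $\Q_\hbar$ commutes with all rotations.
\item (Stability) Every solution of \eqref{H} with $d(\gamma(0))\le\delta_0$ satisfies
\[
\inf_{z\in\R^3}d(\gamma(t)^z)\le C\,d(\gamma(0))\qquad\text{for all }t\in\R.
\]
\item (Comparison with norms) Every state satisfies $d(\gamma)\le C(\|\gamma-\Q_\hbar\|_\X+\|\gamma-\Q_\hbar\|_2^2)$. If $d(\gamma)\le1$, then
\[
\|\gamma-\Q_\hbar\|_\X^2+\|\gamma-\Q_\hbar\|_2^2+\|U_\gamma-U_\hbar\|_*^2\le C\,d(\gamma).
\]
\end{enumerate}
\end{theorem}

No minimizing property of $\Q_\hbar$ and no symmetry of the perturbation is assumed. The estimate has no error term depending on $\hbar$.

The second result concerns arbitrary profiles, continuous or not. With the coherent states $\varphi_{q,p}(x)=(\pi\hbar)^{-3/4}e^{-|x-q|^2/2\hbar+ip\cdot x/\hbar}$, the T\"oplitz quantization and the Husimi transform are
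\[
\Op[f]=\frac1h\int f(q,p)|\varphi_{q,p}\rangle\langle\varphi_{q,p}|\,dqdp,\qquad\Hu[\gamma](q,p)=\langle\varphi_{q,p},\gamma\varphi_{q,p}\rangle.
\]

\begin{theorem}[Quantization of an arbitrary monotone model]\label{thm2}
Let $\Q=F(H_U)$ be a monotone model and let $K>\|\Q\|_{L^\infty}$.
\begin{enumerate}[$(i)$]
\item (Correspondence for all times) For every $\epsilon>0$ there is $\delta>0$ such that, if $\hbar\le\delta$, $\|\gamma(0)\|\le K$ and $\|\gamma(0)-\Op[\Q]\|_\X\le\delta$, then
\[
\sup_{t\in\R}\inf_z\|\gamma(t)^z-\Op[\Q]\|_\X\le\epsilon.
\]
\item (Stable quantization) For small $\hbar$ there are radial monotone steady states $\Q_\hbar$, with $\|\Q_\hbar-\Op[\Q]\|_\X\to0$, which are stable uniformly in $\hbar$. That is, for every $\epsilon>0$ there is $\delta>0$ independent of $\hbar$ such that $\|\gamma(0)\|\le K$ and $\|\gamma(0)-\Q_\hbar\|_\X\le\delta$ imply $\sup_t\inf_z\|\gamma(t)^z-\Q_\hbar\|_\X\le\epsilon$.
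\item (Unstable quantization) Along a sequence $\hbar\to0$ there are radial monotone steady states $\Q_\hbar'$, with $\|\Q'_\hbar-\Op[\Q]\|_\X\to0$, which are not orbitally stable. The linearization at $\Q_\hbar'$ has a positive eigenvalue, and a non-stationary solution converges to $\Q'_\hbar$ in $\X$ as $t\to-\infty$. If $F$ is locally Lipschitz, the profiles can be chosen to converge to $F$ in $C^{0,s}([-\|U\|_{L^\infty},\infty))$ for every $s<1$.
\end{enumerate}
\end{theorem}

\begin{remark}\label{rem}
$(i)$ For the King model and the polytropes with $1\le k<\frac72$, one can take $\Q_\hbar=F(\hat H_{U_\hbar}+c_\hbar)$ with $c_\hbar\to0$. These states are $K'$-regular for a fixed $K'$, so Theorem \ref{thm1} applies to them.\\
$(ii)$ By Theorem \ref{thm2} $(iii)$, monotonicity alone does not imply stability for \eqref{H}, however small $\hbar$ is. Theorem \ref{thm1} fails if the bound on $F'$ is replaced by a H\"older bound of any order less than one.\\
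$(iii)$ We do not decide whether the particular states $F(\hat H_{U_\hbar}+c_\hbar)$ are stable when $F$ is not Lipschitz. Our constants are obtained by compactness.
\end{remark}

The third result removes the mean-field approximation. Let $M=\int\Q$, and let a density matrix $\Gamma$ on $L^2(\R^{3N})$ evolve by
\begin{equation}\label{NB}
i\hbar\partial_t\Gamma=[\mathbf H,\Gamma],\qquad\mathbf H=-\frac{\hbar^2}2\sum_{i=1}^N\Delta_i-\frac MN\sum_{i<j}\frac1{|x_i-x_j|}.
\end{equation}
The state $\Gamma$ defines random positions $x_i$. It also defines random points $(q_i,p_i)$, with the joint Husimi density $h^{-N}\langle\otimes_i\varphi_{q_i,p_i},\Gamma\otimes_i\varphi_{q_i,p_i}\rangle$. We put
\[
\mu_x=\frac MN\sum_i\delta_{x_i},\qquad\mu_{q,p}=\frac MN\sum_i\delta_{(q_i,p_i)}.
\]
Let $\Ga_a$ be the centered Gaussian with covariance $aI$. For measures $\mu$ on $\R^6$ and $\rho$ on $\R^3$, set
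\[
\D(\mu)=\inf_z\|\Ga_1*(\mu^z-\Q)\|_{L^2(\R^6)},\qquad\D(\rho)=\inf_z\|\Ga_1*(\rho^z-\rho_\Q)\|_{L^2(\R^3)}.
\]
For measures of mass $M$, $\D\to0$ means narrow convergence up to translations.

Under permutations of the particles, $L^2(\R^{3N})$ splits into isotypic components $\mathcal H_{\mathbf n}$, indexed by the partitions $\mathbf n=(n_1\ge n_2\ge\cdots)$ of $N$. Given $K>\|\Q\|_{L^\infty}$ and $\delta\in(0,1]$, let
\begin{equation}\label{mdelta}
\mathfrak m(v)=\sup_{|\Omega|=v}\int_\Omega\Q,\qquad\mathfrak m_\delta(v)=\min\{Kv,\mathfrak m(v)+\delta\}.
\end{equation}
Let $\mathcal P_\delta$ be the sum of those $\mathcal H_{\mathbf n}$ for which $\frac MN(n_1+\dots+n_k)\le\mathfrak m_\delta(hk)$ for all $k$. This condition is a generalized Pauli principle.

\begin{theorem}[Stability for the $N$-body flow]\label{thm3}
Let $\Q=F(H_U)$ be a monotone model and let $K>\|\Q\|_{L^\infty}$. There is $c>0$ such that, along any sequence with $\hbar\to0$ and $N\to\infty$, the solution of \eqref{NB} satisfies
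\[
\sup_{|t|\le\exp(cN/\hbar)}\Ex_{\Gamma(t)}\D(\mu_{q,p})\longrightarrow0
\]
in each of the following cases.
\begin{enumerate}[$(i)$]
\item (General data) $\Gamma(0)$ is supported in $\mathcal P_\delta$ with $\delta\to0$, and
\[
\tfrac MN\Tr(\mathbf H\Gamma(0))\to\E(\Q),\qquad\Ex_{\Gamma(0)}\D(\mu_x)\to0.
\]
\item (Product data) $\Gamma(0)=(\gamma/\Tr\gamma)^{\otimes N}$ with $\gamma=F(\hat H_U)$, and $N\hbar^6\to\infty$.
\end{enumerate}
\end{theorem}

A cluster of $N$ classical stars is expected to relax in a time of order $N/\log N$. Theorem \ref{thm3} shows that such relaxation does not occur in the regimes above.

\subsection{Outline of the proof}
Convergence as $\hbar\to0$ says nothing about perturbations smaller than the semi-classical error, and Theorem \ref{thm2} $(iii)$ shows that instabilities can occur at that scale. For Theorem \ref{thm1} we therefore normalize the perturbation before passing to the limit, as was done for \eqref{VP} in \cite{GR2}. The main tool is Lemma \ref{schwarz}. It bounds $|\Trh A(\gamma-\Q_\hbar)|^2$ by $d(\gamma)$, with a constant that converges to the sharp classical one. We apply it to $A=W-\theta(\Q_\hbar)$, where the second term accounts for the conserved Casimir functionals, and arrive at the Antonov inequality of \cite{LMR}. The use of Klein's inequality for relative free energies follows Lewin and Sabin \cite{LS1}.

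The steady states in Theorem \ref{thm2} come from a fixed point argument at prescribed central depth. To make them unstable, we show that levels with different angular momenta cross as $\hbar$ varies, and we insert a small steep step in the profile at a near crossing. This produces an instability of the type described by Thouless \cite{Th}.

The flow \eqref{NB} does not conserve the Casimir functionals of the one-particle density matrix. The key observation for Theorem \ref{thm3} is that it conserves the partition $\mathbf n$, and that $\mathbf n$ bounds every convex Casimir functional from above. These one-sided bounds suffice to create an energy barrier around $\Q$, and an Agmon estimate controls tunnelling through it. The relation between $\mathbf n$ and the spectrum of $\gamma$ comes from quantum spectrum estimation \cite{KW,OW}. The reduction to one particle adapts ideas of L\'evy-Leblond \cite{LL} and Lieb and Yau \cite{LY}.

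\subsection{Organization of the rest of the paper}
Section 2 collects the semi-classical tools, and Section 3 treats the classical models. Theorem \ref{thm1} is proved in Sections 4 and 5, Theorem \ref{thm2} in Sections 6 and 7, and Theorem \ref{thm3} in Section 8.

\section{Preliminaries}

\subsection{Basic inequalities}
Throughout, $0<\hbar\le1$, and $\dot H^1$ carries the norm $\|\cdot\|_*$, so that $\langle U_\gamma,V\rangle_*=\Trh(V\gamma)$. For states, the Lieb--Thirring inequality \cite[Theorem 2.1]{CHS} gives $\|\rho_\gamma\|_{L^{7/5}}\lesssim\|\gamma\|_2^{4/7}\T(\gamma)^{3/7}$ and the first bound in
\begin{equation}\label{LT}
\|\rho_\gamma\|_{L^{5/3}}\lesssim\|\gamma\|^{2/5}\T(\gamma)^{3/5},\qquad\|U_\gamma\|_*\lesssim\|\rho_\gamma\|_{L^{6/5}}\lesssim\|\gamma\|_1^{5/12}\|\gamma\|_2^{1/3}\T(\gamma)^{1/4}.
\end{equation}
The second follows by interpolation. The same bounds hold for classical distributions.

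Let $P=\one(\hat H_W<-a)$ with $a>0$. Then
\begin{equation}\label{P}
\|\Lambda^2P\|+\|\rho_P\|_{L^\infty}\le C(\|W\|_{L^\infty}),\qquad\Trh P\le C_a\|W\|_{L^6}^6.
\end{equation}
Indeed $\Lambda^2=1+2\hat H_W+2W$, so $P\lesssim\Lambda^{-4}$, and $\Lambda^{-4}$ has a bounded density. The last estimate is the Cwikel--Lieb--Rozenblum bound \cite[Lemma 4.3]{CHS}.

For states with decreasingly ordered eigenvalues $\lambda_j(\cdot)$, the Lidskii--Mirsky and Powers--St\o rmer inequalities read
\begin{equation}\label{Mirsky}
h\sum_j|\lambda_j(\gamma)-\lambda_j(\gamma')|^r\le\|\gamma-\gamma'\|_r^r\quad(r=1,2),\qquad\|\sqrt\gamma-\sqrt{\gamma'}\|_2^2\le\|\gamma-\gamma'\|_1.
\end{equation}
We have $\Trh(\gamma\Op[f])=\int f\Hu[\gamma]$, $\|\Op[f]\|_2\le\|f\|_{L^2}$ and $\Hu[\Op[f]]=\Ga_\hbar*f$. Both $\Op$ and $\Hu$ convolve the density with $\Ga_{\hbar/2}$ and add $\frac34\hbar$ times the mass to $\T$.

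We also use three elementary facts about Newtonian potentials.
\begin{enumerate}[(N1)]
\item If $\rho_n$ is tight and bounded in $L^1\cap L^2$, its potentials are precompact in $\dot H^1\cap C_0$.
\item By the Hausdorff--Young inequality, $\int_{|\xi|>R}|\hat\rho|^2|\xi|^{-2}d\xi\lesssim R^{-7/5}\|\rho\|_{L^{5/3}}^2$.
\item Let $V$ and $W$ be the potentials of non-negative functions in $L^1\cap L^{6/5}$ and $L^1\cap L^\infty$, respectively. Then $z\mapsto\langle V^z,W\rangle_*$ is $C^1$, non-negative and vanishes at infinity. Hence $\inf_z\|V^z-W\|_*$ is attained, and at a minimizer $V^z-W\perp\partial_iW$ for $i=1,2,3$.
\end{enumerate}

\subsection{Weyl's law and strong convergence}
Let $\hbar=\hbar_n\to0$. We say that a bounded sequence of operators $B_n$ has \emph{symbol} $b$ if $\|(B_n-b(q,p))\varphi_{q,p}\|\to0$ for a.e.\ $(q,p)$. Symbols of sums and products are the sums and products of the symbols. Multiplication by $V\in C_b(\R^3)$ has symbol $V(q)$.

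\begin{lemma}[Weyl's law]\label{weyl}
Let $W_n\to W$ in $C_0(\R^3)$. Let $m_n$ be Borel functions which are locally bounded uniformly in $n$ and vanish on $[-a,\infty)$ for some $a>0$. Suppose that, for a.e.\ $e$, $m_n(e_n)\to m(e)$ whenever $e_n\to e$. Then $m_n(\hat H_{W_n})$ has symbol $m(H_W)$. If $B_n$ has symbol $b$, then
\[
\Trh\big(B_nm_n(\hat H_{W_n})\big)\to\int_{\R^6}b\,m(H_W).
\]
In particular, if $m_n\ge0$, the densities of $m_n(\hat H_{W_n})$ converge narrowly and are tight.
\end{lemma}

\begin{proof}
A direct computation gives $\|(\hat H_{W_n}-H_W(q,p))\varphi_{q,p}\|\to0$. So the spectral measure of $\varphi_{q,p}$ concentrates at $H_W(q,p)$. Preimages of null sets under $H_W$ are null, and the first claim follows.

For $P_n=\one(\hat H_{W_n}<-a)$, this gives $\|P_n\varphi_{q,p}\|^2\to\one(H_W<-a)$ a.e. Moreover
\[
\int\|P_n\varphi_{q,p}\|^2dqdp=\Trh P_n\to|\{H_W<-a\}|.
\]
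This is the usual Weyl law \cite[Theorem 4.1]{CHS}, after comparing $W_n$ with $W'\pm\epsilon$, $W'\in C_c$, by the min-max principle. The trace in question equals $\int\langle P_n\varphi_{q,p},B_nm_n(\hat H_{W_n})P_n\varphi_{q,p}\rangle dqdp$. The integrand is bounded by $C\|P_n\varphi_{q,p}\|^2$, so generalized dominated convergence applies.
\end{proof}

\begin{lemma}\label{norms}
Let $P$ be a projection and let $\gamma$ and $\gamma'=P\gamma'P$ be states. Suppose that $\|\Lambda^2P\|$, $\Trh P$, $\|\gamma'\|$ and $\|\gamma-\gamma'\|_2$ are $O(1)$. Then $\gamma_+=P^\perp\gamma P^\perp$ satisfies
\[
\|\gamma-\gamma'\|_\X\lesssim\|\gamma-\gamma'\|_2+\|\gamma_+\|_\X^{1/2}+\|\gamma_+\|_\X,\qquad\|\gamma_+\|_\X\le\|\gamma\|_\X-\|\gamma'\|_\X+C\|\gamma-\gamma'\|_2.
\]
\end{lemma}

\begin{proof}
Write $D=\gamma-\gamma'=PDP+P\gamma P^\perp+P^\perp\gamma P+\gamma_+$. We have $\|PDP\|_\X\lesssim\|P\|_2\|D\|_2$ and
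\[
\|\Lambda P\gamma P^\perp\Lambda\|_1\le\|\Lambda P\sqrt\gamma\|_2\|\gamma_+\|_\X^{1/2}\lesssim\|\gamma_+\|_\X^{1/2}.
\]
This proves the first bound. For the second, $D-\gamma_+=PD+P^\perp DP$, so $|\Trh\Lambda(D-\gamma_+)\Lambda|\le2\|\Lambda^2P\|_2\|D\|_2$.
\end{proof}

\begin{lemma}[Criterion for strong convergence]\label{strong}
Let $\Q=F(H_U)$ be a monotone model. If states $\gamma_n$ satisfy
\[
\|\gamma_n\|_\X\to\int(1+|p|^2)\Q,\qquad\limsup_n\|\gamma_n\|_2^2\le\int\Q^2,\qquad\int\Q\,\Hu[\gamma_n]\to\int\Q^2,
\]
then $\|\gamma_n-\Op[\Q]\|_\X\to0$. This applies to $\gamma_n=F_n(\hat H_{W_n})$ if $W_n\to U$ in $C_0$ and the $F_n$ are profiles with a common $e_0$ that converge to $F$ a.e.
\end{lemma}

\begin{proof}
Expanding the square shows that $\|\gamma_n-\Op[\Q]\|_2\to0$. The hypotheses hold for $\Op[\Q]$. By Lemma \ref{weyl} they hold for $F_n(\hat H_{W_n})$, and in particular for $\gamma'=F(\hat H_U)$. Lemma \ref{norms} with $P=\one(\hat H_U<e_0)$ now shows that both $\gamma_n-\gamma'$ and $\Op[\Q]-\gamma'$ tend to zero in $\X$.
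\end{proof}

\section{Properties of the classical models}

Fix a monotone model $\Q=F(H_U)$ and $K>\|\Q\|_{L^\infty}$. Let $\omega=-dF$, so that $\Q=\int\one(H_U<e)\,d\omega(e)$ a.e. Put
\[
\Phi(u)=\int(u-\tfrac{|p|^2}2)_+dp=c\,u_+^{5/2},\qquad\rho_e=\Phi'(e+U),\qquad w_e=\Phi''(e+U),
\]
and $v_e=\int\rho_e=|\{H_U<e\}|$. Then $-\Delta U=4\pi g(U)$, where $g(u)=\int\Phi'(e+u)\,d\omega(e)$ is $C^1$ and vanishes for $u\le|e_0|$.

Positive solutions of such an equation that vanish at infinity are radial about some point, provided $g'\le0$ near zero \cite{LN}. We take this point as the origin. Then $U\in C^2$ and $U'(r)<0$ for $r>0$. The density $\rho_\Q=g(U)\in C_c^1$ is strictly decreasing on its support. In the rest of this section, $e$ ranges over $(-U(0),e_0]$, where $\omega$ is finite.

The next two propositions are variants of results of \cite{LMR}. We need them for all profiles and under one-sided constraints, so we give proofs.

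\begin{proposition}[Antonov inequality]\label{antonov}
Let $\mathcal B(V)=\int\big(\min_{c\in\R}\int w_e(V-c)^2dx\big)d\omega(e)$. There is $\kappa>0$ such that $\mathcal B(V)\le(1-\kappa)\|V\|_*^2$ for all $V\in\dot H^1$ orthogonal to $\partial_1U,\partial_2U,\partial_3U$.
\end{proposition}

\begin{proof}
The form $\mathcal B$ is bounded on $L^2$ of a ball, hence weakly continuous on $\dot H^1$. It therefore suffices to show that $\mathcal B(V)<\|V\|_*^2$ unless $V$ is a combination of the $\partial_iU$. Both forms decouple over spherical harmonics.

Let $V=v(r)Y_\ell$ with $\ell\ge1$, so that $\mathcal B(V)=\int g'(U)V^2$. The function $\psi=-U'>0$ solves $-\psi''-\frac2r\psi'+\frac2{r^2}\psi=4\pi g'(U)\psi$. Hence
\[
4\pi\big(\|V\|_*^2-\mathcal B(V)\big)\ge\int_0^\infty\Big\{r^2\psi^2\big((v/\psi)'\big)^2+(\ell(\ell+1)-2)v^2\Big\}dr.
\]
This is an identity for $v\in C_c^\infty(0,\infty)$, and it follows in general by density and Fatou's lemma. For $v\ne0$, the right side vanishes only if $\ell=1$ and $v$ is a multiple of $\psi$.

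Let $V\ne0$ be radial. Fix $e$, and put $d\mu=w_er^2dr$ and $\zeta=-2(e+U)-rU'$. Since $3\rho_e=2(e+U)w_e$, we have
\[
(r^3\rho_e)'=-\zeta w_er^2,\qquad\zeta'=|U'|+4\pi r\rho_\Q>0.
\]
Thus $\int\zeta\,d\mu=0$ and $\int_t^\infty\zeta\,d\mu=t^3\rho_e(t)$. By the Cauchy--Schwarz inequality and Fubini's theorem,
\begin{align*}
\min_c\int(V-c)^2d\mu&=\frac1{|\mu|}\iint_{r<s}(V(s)-V(r))^2d\mu d\mu\\
&\le\frac1{|\mu|}\iint_{r<s}(\zeta(s)-\zeta(r))\int_r^s\frac{V'^2}{\zeta'}dt\,d\mu d\mu=\int_0^\infty\frac{t^3\rho_e}{\zeta'}V'^2dt.
\end{align*}
Integration in $e$ gives
\[
\mathcal B(V)\le\int_0^\infty\frac{4\pi r\rho_\Q}{|U'|+4\pi r\rho_\Q}V'^2r^2dr<\|V\|_*^2.\qedhere
\]
\end{proof}

In \eqref{mdelta} we have $\mathfrak m(v)=\int\min\{v,v_e\}\,d\omega(e)$, so $\mathfrak m_\delta$ is concave. Let $\mathcal A_\delta$ be the set of $f\ge0$ with $\T(f)<\infty$ such that $\int_\Omega f\le\mathfrak m_\delta(|\Omega|)$ for all $\Omega\subset\R^6$ of finite measure. Such an $f$ satisfies $f\le K$ and $\int f\le M+\delta$. Taking $\Omega=\{f>s\}$ gives $\int(f-s)_+\le\int(\Q-s)_++\delta$. Integrating over $s\in(0,K)$ and using \eqref{LT}, we get
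\begin{equation}\label{Adelta}
\int f^2\le\int\Q^2+2K\delta,\qquad\E(f)\ge\tfrac12\T(f)-C.
\end{equation}

\begin{proposition}[Local minimality]\label{local}
There is $r_0>0$ with the following property. Let $\delta_n\to0$ and $f_n\in\mathcal A_{\delta_n}$, with $\D(\rho_{f_n})\le r_0$ and $\limsup\E(f_n)\le\E(\Q)$. Then, after translations, $f_n\to\Q$ in $L^1\cap L^2$, $U_{f_n}\to U$ in $\dot H^1$, and $\T(f_n)\to\T(\Q)$.
\end{proposition}

\begin{proof}
Let $f\in\mathcal A_\delta$ satisfy $\E(f)\le\E(\Q)+1$ and $\D(\rho_f)\le r_0$. Then $\rho_f$ is bounded in $L^1\cap L^{5/3}$, and $W=U_f$ is bounded in $C_0$. By (N3) we may translate $f$ so that $V=W-U$ has minimal norm and is orthogonal to the $\partial_iU$. Splitting the frequencies at $1/R$ and $R$ and using (N2), we obtain $\|V\|_*^2\lesssim R^{-1}+C_Rr_0^2$. So $\|V\|_*$ is small if $r_0$ is small.

Let $v(y)=|\{H_W<y\}|$. For any measurable choice of $y_e\le0$,
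\begin{align*}
\int H_Wf&\ge-\int_{-\|W\|_{L^\infty}}^0\Big(\int_{H_W<y}f\Big)dy\ge-\int\!\!\int_{-\infty}^0\min\{v(y),v_e\}\,dy\,d\omega(e)-C\delta\\
&\ge\int\Big\{y_ev_e-\int\Phi(y_e+W)\,dx\Big\}d\omega(e)-C\delta.
\end{align*}
There is equality for $f=\Q$, $y_e=e$ and $\delta=0$.

Fix a small $\epsilon>0$. We take $y_e=e-c_e$, where $c_e$ is the $w_e$-mean of $V$ if $e>\epsilon-U(0)$, and $c_e=0$ otherwise. In the second case $w_e\lesssim\sqrt\epsilon$. For small $r_0$ we have $|c_e|\le C_\epsilon\|V\|_*\le|e_0|/2$.

Expand $\Phi(e+U+V-c_e)$ to second order at $e+U$. The remainder is $O(|V-c_e|^{5/2})$. Outside the ball $\{U\ge|e_0|/4\}$ it vanishes unless $V>|e_0|/4$, so there it is $O(V^6)$. The terms linear in $c_e$ cancel. So do those linear in $V$, because $\E(f)=\int H_Wf+\frac12\|W\|_*^2$ and $\int\rho_\Q V=\langle U,V\rangle_*$. We obtain
\[
\E(f)-\E(\Q)\ge\tfrac12\|V\|_*^2-\tfrac12\mathcal B(V)-C\sqrt\epsilon\|V\|_*^2-C_\epsilon\|V\|_*^{5/2}-C\delta\ge\tfrac\kappa4\|V\|_*^2-C\delta,
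\]
if first $\epsilon$ and then $r_0$ are chosen small.

For the given sequence this shows that $U_{f_n}\to U$ and $\E(f_n)\to\E(\Q)$. Hence $\T(f_n)\to\T(\Q)$ and $\int H_U(f_n-\Q)\to0$. The functions $\psi_n(y)=\int_{H_U<y}(\Q-f_n)$ satisfy
\[
\psi_n\ge-\delta_n,\qquad\int_{-U(0)}^0\psi_n\,dy\le\int H_U(f_n-\Q).
\]
They are uniformly Lipschitz on $[-U(0),e_0]$, so they tend to zero uniformly there. Therefore $\int\Q(\Q-f_n)=\int\psi_n\,d\omega\to0$, and \eqref{Adelta} gives $f_n\to\Q$ in $L^2$. Convergence in $L^1$ follows, since $\Q$ has compact support and $\int f_n\le M+\delta_n$.
\end{proof}

We call a state $\gamma$ \emph{$\delta$-admissible} if $\Trh(\Pi\gamma)\le\mathfrak m_\delta(\Trh\Pi)$ for every finite-rank projection $\Pi$. This depends only on the eigenvalues of $\gamma$, and it implies $\|\gamma\|\le K$.

\begin{lemma}\label{adm}
If $\gamma$ is $\delta$-admissible, then $\Hu[\gamma]\in\mathcal A_\delta$ and $\|\gamma\|_2^2\le\int\Q^2+2K\delta$. Every state with $\|\gamma\|\le K$ and $\|\gamma-\Op[\Q]\|_1\le\delta$ is $\delta$-admissible.
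\end{lemma}

\begin{proof}
The operator $A=\Op[\one_\Omega]$ satisfies $0\le A\le1$ and $\Trh A=|\Omega|$. Since $A=\int_0^1\one(A>s)\,ds$, Jensen's inequality gives $\int_\Omega\Hu[\gamma]=\Trh(A\gamma)\le\mathfrak m_\delta(|\Omega|)$. The bound on $\|\gamma\|_2$ is proved like \eqref{Adelta}, with $\Pi=\one(\gamma>s)$. Finally, $0\le\Hu[\Pi]\le1$ and $\int\Hu[\Pi]=\Trh\Pi$, so $\Trh(\Pi\Op[\Q])=\int\Q\,\Hu[\Pi]\le\mathfrak m(\Trh\Pi)$.
\end{proof}

\section{Properties of the quantum steady states}

In this section and the next, $\Q_\hbar$ is $K$-regular, $\hat H=\hat H_{U_\hbar}$ and $a=\frac1{2K}$. Implicit constants depend only on $K$. The profile includes the term added before \eqref{beta}, so the measure $|F''|$ has mass at most $K+1$.

\begin{proposition}[Compactness]\label{compact}
After a translation, $U_\hbar(0)\ge a$ and
\begin{equation}\label{unif}
\|U_\hbar\|_{L^6\cap L^\infty}+\|\rho_{\Q_\hbar}\|_{L^\infty}+\int e^{\sqrt a|x|}\rho_{\Q_\hbar}dx\lesssim1.
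\end{equation}
Every sequence of such translated states with $\hbar\to0$ has a subsequence along which the profiles converge locally uniformly to some $F$ and $U_\hbar\to U$ in $\dot H^1\cap C_0$, where $F(H_U)$ is a monotone model.
\end{proposition}

\begin{proof}
Write $\rho=\rho_{\Q_\hbar}$ and $\Q_\hbar=\sum\lambda_j|\phi_j\rangle\langle\phi_j|$, where the $\phi_j$ are real and $\hat H\phi_j=e_j\phi_j$ with $e_j<-2a$. Since $\Trh(\hat H\Q_\hbar)\le0$, \eqref{LT} gives $\T(\Q_\hbar)\le\|U_\hbar\|_*^2\lesssim\T(\Q_\hbar)^{1/2}$. So $\rho$ is bounded in $L^1\cap L^{5/3}$, and $U_\hbar$ is bounded in $L^6\cap L^\infty$. Then $\rho\lesssim1$ by \eqref{P}.

The set $\Omega=\{U_\hbar\ge a\}$ is compact and non-empty. For $\vartheta=\min\{\sqrt a\operatorname{dist}(x,\Omega),n\}$,
\[
\frac{\hbar^2}2\int|\nabla(e^\vartheta\phi_j)|^2=\int\big(U_\hbar+e_j+\tfrac{\hbar^2}2|\nabla\vartheta|^2\big)e^{2\vartheta}\phi_j^2.
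\]
The bracket is at most $-a/2$ outside $\Omega$, and $\vartheta=0$ on $\Omega$. Letting $n\to\infty$ and summing over $j$, we find
\begin{equation}\label{agmon}
\int e^{2\sqrt a\operatorname{dist}(x,\Omega)}\Big(\rho+h\sum_j\lambda_j|\hbar\nabla\phi_j|^2\Big)dx\lesssim1.
\end{equation}

It remains to bound $R=\operatorname{diam}\Omega$. Let $r_1=2K/a$. For $x\in\Omega$,
\[
a\le U_\hbar(x)\le\frac a2+C\Big(\int_{B(x,r_1)}\rho\Big)^{1/2}.
\]
Each such ball therefore has mass $\gtrsim1$, and $\Omega$ is covered by $O(1)$ balls of radius $2r_1$. Choose coordinates and $x^\pm\in\Omega$ so that $x^+-x^-=(R,0,0)$. If $R$ is large, some plane $\{x_1=y_0\}$ separating $x^+$ from $x^-$ lies at distance $\gtrsim R$ from $\Omega$.

Let $\chi(x_1)$ be a smooth non-decreasing cutoff, equal to $0$ for $x_1\le y_0-1$ and to $1$ for $x_1\ge y_0+1$. Multiply the equation for $\phi_j$ by $2\chi\partial_1\phi_j+\chi'\phi_j$, integrate and sum. This gives
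\begin{align*}
h\sum_j\lambda_j\int\chi'|\hbar\partial_1\phi_j|^2-\frac{\hbar^2}4\int\chi'''\rho&=-\int\chi\rho\,\partial_1U_\hbar\\
&=\frac12\iint\frac{(\chi(x_1)-\chi(y_1))(x_1-y_1)}{|x-y|^3}\rho(x)\rho(y)\,dxdy.
\end{align*}
The last integrand is non-negative, and the balls $B(x^\pm,r_1)$ contribute $\gtrsim R^{-2}$. The left side is $O(e^{-cR})$ by \eqref{agmon}. Hence $R\lesssim1$, and \eqref{unif} follows once we translate so that $0\in\Omega$.

A convergent subsequence exists by (N1) and the Arzel\`a--Ascoli theorem. By Lemma \ref{weyl}, $\rho$ converges to the density of $F(H_U)$, whose potential is therefore $U$. The limit is non-zero because $U(0)\ge a$.
\end{proof}

\section{Proof of Theorem \ref{thm1}}

\subsection{The relative free energy}
Let $\gamma=\sum\nu_k|u_k\rangle\langle u_k|$ be a state, where $(u_k)$ is an orthonormal basis, and let $D=\gamma-\Q_\hbar$. Put
\[
s(\nu,e)=\beta(\nu)+\nu e+G(e)=\sup_{\tau\in\R}\Big\{(\nu-F(e))\tau-\int_0^\tau\big(F(e-y)-F(e)\big)dy\Big\}.
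\]
Then $s\ge0$ and $s(F(e),e)=0$, so
\begin{equation}\label{dsum}
d(\gamma)=h\sum_k\langle u_k,s(\nu_k,\hat H)u_k\rangle.
\end{equation}
Suppose that $|F'|\le m$ a.e.\ on $[e-\epsilon,e+\epsilon]$. The choice $\tau=(\nu-F(e))/(m+\epsilon^{-1}|\nu-F(e)|)$ satisfies $|\tau|\le\epsilon$ and gives
\begin{equation}\label{scalar}
|\nu-F(e)|^2\le2s(\nu,e)\big(m+\epsilon^{-1}|\nu-F(e)|\big).
\end{equation}

\begin{lemma}\label{dbounds}
Theorem \ref{thm1} $(iii)$ holds. Moreover, let $P=\one(\hat H<-a)$ and $\gamma_+=P^\perp\gamma P^\perp$. If $d(\gamma)\le1$, then
\begin{equation}\label{split}
\rho_D=\sqrt{\rho_P}\,\eta+\rho_{\gamma_+},\qquad\|\eta\|_{L^2}\lesssim d(\gamma)^{1/2},\qquad\|U_{\gamma_+}\|_*\lesssim d(\gamma)^{5/6}.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{scalar} with $m=K+1$ and $\epsilon=\infty$, and by \eqref{dsum}, we have $\|D\|_2^2\lesssim d(\gamma)$. Since $\beta(\nu)\ge2a\nu$, we have $s(\nu,e)\ge\nu(e+2a)\one(e\ge-a)$. Therefore
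\[
d(\gamma)\ge\Trh((\hat H+2a)\gamma_+)\gtrsim\|\gamma_+\|_\X.
\]
Lemma \ref{norms} now bounds $\|D\|_\X$. As $\|\gamma_+\|_2\le\|D\|_2$, the bound on $U_{\gamma_+}$ follows from \eqref{LT}. For every bounded function $V$,
\[
|\Trh V(PD+P^\perp DP)|\le2\|D\|_2\Big(\int V^2\rho_P\Big)^{1/2}.
\]
This gives \eqref{split} by duality. Together with \eqref{P} it yields $\|U_D\|_*\lesssim d(\gamma)^{1/2}$.

Finally, the supremum in \eqref{beta} is attained where $F(e)=\nu$, so $0\le\beta'(\nu)\le\|U_\hbar\|_{L^\infty}+\nu$. Thus $|\beta(\nu)-\beta(\lambda)|\lesssim|\nu-\lambda|+|\nu-\lambda|^2$ for $\lambda\le K$. The upper bound on $d$ follows from \eqref{Mirsky}.
\end{proof}

\begin{lemma}[Schwarz inequality for the relative free energy]\label{schwarz}
Let $m$ be continuous and vanish on $[-a,\infty)$. Suppose that $|F'|\le m(e)$ a.e.\ on $[e-\epsilon,e+\epsilon]$, for every $e$. Then, for every bounded self-adjoint $A$,
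\[
|\Trh(AD)|^2\le2d(\gamma)\Big\{\Trh\big(A^2m(\hat H)\big)+\frac1\epsilon\big\|A\sqrt\gamma-\sqrt{\Q_\hbar}A\big\|_2\big\|A\sqrt\gamma+\sqrt{\Q_\hbar}A\big\|_2\Big\}.
\]
\end{lemma}

\begin{proof}
We have $\Trh(AD)=h\sum_k\langle Au_k,(\nu_k-F(\hat H))u_k\rangle$. Apply \eqref{scalar} and the Cauchy--Schwarz inequality in the spectral representation of $\hat H$. By \eqref{dsum},
\[
|\Trh(AD)|^2\le2d(\gamma)\,h\sum_k\big\langle Au_k,\big(m(\hat H)+\epsilon^{-1}|\nu_k-\Q_\hbar|\big)Au_k\big\rangle.
\]
Now $|\nu_k-\Q_\hbar|=|\sqrt{\nu_k}-\sqrt{\Q_\hbar}|(\sqrt{\nu_k}+\sqrt{\Q_\hbar})$ and $(\sqrt{\nu_k}\pm\sqrt{\Q_\hbar})Au_k=(A\sqrt\gamma\pm\sqrt{\Q_\hbar}A)u_k$. A second use of the Cauchy--Schwarz inequality finishes the proof.
\end{proof}

\subsection{Uniform coercivity}
The quantities
\[
\mathcal J(\gamma)=\E(\gamma)+\Trh\beta(\gamma),\qquad\Sigma(\gamma)^2=h\sum_j|\lambda_j(\gamma)-\lambda_j(\Q_\hbar)|^2
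\]
are conserved by \eqref{H} and invariant under translations and rotations. Expanding the potential energy gives
\begin{equation}\label{identity}
\mathcal J(\gamma)-\mathcal J(\Q_\hbar)=d(\gamma)-\tfrac12\|U_\gamma-U_\hbar\|_*^2.
\end{equation}

\begin{proposition}\label{coercive}
There are $\hbar_0,\delta_1,C>0$, depending only on $K$, such that
\[
\mathcal J(\gamma)-\mathcal J(\Q_\hbar)+C\,\Sigma(\gamma)^2\ge C^{-1}d(\gamma)
\]
whenever $\hbar\le\hbar_0$, $d(\gamma)\le\delta_1$ and $U_\gamma-U_\hbar\perp\partial_iU_\hbar$ for $i=1,2,3$.
\end{proposition}

\begin{proof}
Suppose that for each $n$ the claim fails with $\hbar_0=\delta_1=C^{-1}=\frac1n$, for a steady state $\Q_n=F_n(\hat H_n)$ with potential $U_n$ and a state $\gamma_n=\Q_n+D_n$. Write $d_n=d(\gamma_n)$, $\Sigma_n=\Sigma(\gamma_n)$ and $t_n=\|U_{D_n}\|_*$. By \eqref{identity} and Lemma \ref{dbounds},
\begin{equation}\label{contra}
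2(1-\tfrac1n)d_n+2n\Sigma_n^2<t_n^2\lesssim d_n\to0.
\end{equation}
Translate and pass to a subsequence as in Proposition \ref{compact}, with limit $\Q=F(H_U)$. We may also assume that $|F_n''|$ converges vaguely to a finite measure $\bar\nu$.

\emph{Step 1: the limiting direction.} The densities $\rho_{P_n}$ are bounded and, by Lemma \ref{weyl}, tight. By \eqref{split}, \eqref{contra} and (N1), a subsequence of $V_n=U_{D_n}/t_n$ converges strongly in $\dot H^1$ to some $V$ with $\|V\|_*=1$. By \eqref{unif}, $\partial_iU_n\rightharpoonup\partial_iU$ in $\dot H^1$. Hence $V\perp\partial_iU$, and $\mathcal B(V)<1$ by Proposition \ref{antonov}.

Choose $W\in C_c^\infty(\R^3)$ so close to $V$ that $\mathcal B(W)<\langle V,W\rangle_*^2$. Let $c(e)$ be the $w_e$-mean of $W$. Since $dp=w_e\,de$ for functions of $e=H_U$,
\[
\mathcal B(W)=\int_{\R^6}|F'(H_U)|\big(W-c(H_U)\big)^2.
\]
The map $F$ is injective off an $|F'|de$-null set, and it carries $|F'|de$ to Lebesgue measure. So $c$ can be approximated in $L^2((-U(0),0),|F'|de)$ by functions $\theta\circ F$ with $\theta\in C_c^\infty(0,\infty)$. We fix such a $\theta$ with
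\begin{equation}\label{choice}
\int_{\R^6}|F'(H_U)|\big(W-\theta(\Q)\big)^2<\langle V,W\rangle_*^2.
\end{equation}

\emph{Step 2: the Casimir constraint.} Let $\Theta'=\theta$ and $\Theta(0)=0$. Apply the bound $|\Theta(\nu)-\Theta(\lambda)-\theta(\lambda)(\nu-\lambda)|\le C_\theta(\nu-\lambda)^2$ with $\nu=\nu_k$ and $\lambda=\Q_n$, take the expectation in $u_k$, and sum. This gives Klein's inequality
\[
\big|\Trh\big(\Theta(\gamma_n)-\Theta(\Q_n)-\theta(\Q_n)D_n\big)\big|\le C_\theta\|D_n\|_2^2=O(t_n^2).
\]
Applied to the ordered eigenvalues, the same bound gives
\[
\big|\Trh\big(\Theta(\gamma_n)-\Theta(\Q_n)\big)\big|\le\|\theta(\Q_n)\|_2\Sigma_n+C_\theta\Sigma_n^2=o(t_n).
\]
Hence $A_n=W-\theta(\Q_n)$ satisfies $t_n^{-1}\Trh(A_nD_n)\to\langle V,W\rangle_*$.

\emph{Step 3: passage to the limit.} For $0<\epsilon\le a/2$ let
\[
m_{n,\epsilon}(e)=\frac{F_n(e-\epsilon)-F_n(e+\epsilon)}{2\epsilon}+\int\Big(2-\frac{|y-e|}\epsilon\Big)_+d|F_n''|(y).
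\]
The first term is the mean of $|F_n'|$ on $[e-\epsilon,e+\epsilon]$, and the second bounds its oscillation there. So Lemma \ref{schwarz} applies. As $n\to\infty$, $m_{n,\epsilon}$ converges locally uniformly to the function $m_\epsilon$ defined in the same way by $F$ and $\bar\nu$. As $\epsilon\to0$, $m_\epsilon\to|F'|$ boundedly and a.e.

By Lemma \ref{weyl},
\[
\|[W,\sqrt{\Q_n}]\|_2^2=2\Trh(W^2\Q_n)-2\Trh(W\sqrt{\Q_n}W\sqrt{\Q_n})\to0.
\]
Since $\|D_n\|_1\to0$, \eqref{Mirsky} gives $\|A_n\sqrt{\gamma_n}-\sqrt{\Q_n}A_n\|_2\to0$. The corresponding norm with a plus sign is bounded. Now divide the inequality of Lemma \ref{schwarz} by $t_n^2$. By \eqref{contra}, Step 2 and Lemma \ref{weyl},
\[
\langle V,W\rangle_*^2\le\int_{\R^6}m_\epsilon(H_U)\big(W-\theta(\Q)\big)^2.
\]
Letting $\epsilon\to0$ contradicts \eqref{choice}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Part $(iii)$ is in Lemma \ref{dbounds}. By \eqref{identity},
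\[
\bar d(\gamma):=\inf_zd(\gamma^z)=\mathcal J(\gamma)-\mathcal J(\Q_\hbar)+\tfrac12\inf_z\|U_\gamma^z-U_\hbar\|_*^2.
\]
By (N3) the infimum is attained, and the minimizer satisfies the orthogonality condition of Proposition \ref{coercive}. Thus
\begin{equation}\label{gap}
\bar d(\gamma)\le\delta_1\quad\Longrightarrow\quad\bar d(\gamma)\le C\big(\mathcal J(\gamma)-\mathcal J(\Q_\hbar)+C\,\Sigma(\gamma)^2\big).
\end{equation}
Along a solution, $\bar d$ is continuous and the right side is constant. By \eqref{identity}, \eqref{Mirsky} and Lemma \ref{dbounds}, this constant is at most $C'd(\gamma(0))$ for some $C'\ge1$. With $\delta_0=\delta_1/(2C')$, a continuity argument proves $(ii)$.

For $R\in SO(3)$, the right side of \eqref{gap} vanishes at $R\Q_\hbar R^*$. The continuous function $R\mapsto\bar d(R\Q_\hbar R^*)$ therefore takes no value in $(0,\delta_1]$. It vanishes at the identity, hence everywhere. So $R\Q_\hbar R^*$ is a translate of $\Q_\hbar$. The center of mass exists by \eqref{unif}, and if we place it at the origin, this translation is trivial. This proves $(i)$.
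\end{proof}

\section{Quantum states from classical models}

From now on $\Q=F(H_U)$ and $K$ are as in Section 3. Changing $F$ below $-U(0)-1$, we assume that it is constant there.

\begin{proof}[Proof of Theorem \ref{thm2} $(i)$]
Let $\hbar_n\to0$, $\|\gamma_n(0)\|\le K$ and $\|\gamma_n(0)-\Op[\Q]\|_\X\le\delta_n\to0$. The initial densities converge to $\rho_\Q$ in $L^1$ and are bounded in $L^{5/3}$, so $\E(\gamma_n(0))\to\E(\Q)$. By Lemma \ref{adm} and the conservation of eigenvalues, $\gamma_n(t)$ is $\delta_n$-admissible and $f_n(t)=\Hu[\gamma_n(t)]\in\mathcal A_{\delta_n}$. By \eqref{LT} and (N2), the kinetic energies are bounded and $\E(f_n(t))\to\E(\Q)$, uniformly in $t$.

The function $\D(\rho_{f_n(t)})$ is continuous in $t$ and tends to zero at $t=0$. By Proposition \ref{local}, for large $n$ it never takes the value $r_0$, so it stays below $r_0$. Proposition \ref{local} therefore applies to $f_n(t_n)$ for any times $t_n$. Lemmas \ref{adm} and \ref{strong} then give $\inf_z\|\gamma_n(t_n)^z-\Op[\Q]\|_\X\to0$.
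\end{proof}

Let $Y$ be the space of radial functions in $C_0(\R^3)$. The operator
\[
\mathcal RV=\tfrac1{|x|}*\big(g'(U)(V-V(0))\big)
\]
is compact on $Y$. If $V=\mathcal RV$, then $y=V-V(0)$ solves the Volterra equation $y(r)=-4\pi\int_0^r(s-s^2/r)g'(U)y\,ds$. So $y=0$, and $V=0$. Hence $1-\mathcal R$ is invertible.

An \emph{$\eta$-approximation} is a continuous profile $\tilde F\le\sup F+1$ that vanishes on $[e_0/2,\infty)$ and satisfies $\int_{-1/\eta}^0|\tilde F-F|\le\eta$. For such $\tilde F$ and for $V\in Y$ with $\|V\|_{L^\infty}\le|e_0|/8$, put
\[
\gamma[V,\tilde F,\hbar]=\tilde F\big(\hat H_{U+V}+V(0)\big),\qquad S[V,\tilde F,\hbar]=(1-\mathcal R)^{-1}\big(U_{\gamma[V,\tilde F,\hbar]}-U-\mathcal RV\big).
\]
If $S[V,\tilde F,\hbar]=V$, then $\gamma[V,\tilde F,\hbar]$ has potential $U+V$, so it is a radial monotone steady state.

The rank of $\gamma[V,\tilde F,\hbar]$ is at most that of $\one(\hat H_U<e_0/4)$. By \eqref{P}, its density is uniformly bounded in $L^1\cap L^\infty$. Norm resolvent continuity and the rank bound show that $S$ is continuous in $(V,\tilde F,\hbar)$ for $\hbar>0$, with the uniform norm on $\tilde F$.

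\begin{lemma}\label{invariant}
For every small $r>0$ there are $\eta(r)\in(0,r)$ and a non-empty compact convex set $\mathcal K_r\subset\{V\in Y:\|V\|_{L^\infty}\le r\}$ such that $S[\cdot,\tilde F,\hbar]$ maps $\mathcal K_r$ into itself whenever $\hbar\le\eta(r)$ and $\tilde F$ is an $\eta(r)$-approximation.
\end{lemma}

\begin{proof}
Since $(1-\mathcal R)^{-1}=1+\mathcal R(1-\mathcal R)^{-1}$, each value of $S$ is the potential of a radial function uniformly bounded in $L^1\cap L^\infty$. It is therefore $A$-Lipschitz and bounded by $A/|x|$, for a fixed $A$. Let $\mathcal K_r$ consist of the $V\in Y$ with these two properties and $\|V\|_{L^\infty}\le r$.

By Lemma \ref{weyl}, (N1) and the compactness of $\mathcal K_r$, the map $S[\cdot,\tilde F,\hbar]$ converges uniformly on $\mathcal K_r$, as $\hbar,\eta\to0$, to
\[
V\mapsto(1-\mathcal R)^{-1}\Big(\tfrac1{|x|}*g(U+V-V(0))-U-\mathcal RV\Big).
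\]
As $g\in C^1$ and all densities here are supported in a fixed ball, this is $o(\|V\|_{L^\infty})$. For small $r$ its norm on $\mathcal K_r$ is at most $r/2$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2} $(ii)$]
Take $r_j\to0$ and smooth $\frac12\eta(r_j)$-approximations $F_j\le\sup F$ that are constant near $-\infty$. For $\hbar\le\eta(r_j)$, Schauder's theorem gives a fixed point of $S[\cdot,F_j,\hbar]$ in $\mathcal K_{r_j}$. The resulting steady state $\Q_{\hbar,j}$ is $K_j$-regular, with $K_j$ independent of $\hbar$.

Choose $\hbar_j\downarrow0$ with $\hbar_j\le\min\{\eta(r_j),\hbar_0(K_j)\}$, and set $\Q_\hbar=\Q_{\hbar,j}$ for $\hbar_{j+1}<\hbar\le\hbar_j$. By Lemma \ref{strong}, $\|\Q_\hbar-\Op[\Q]\|_\X\to0$. Given $\epsilon$, part $(i)$ therefore provides a $\delta$ that works for all $\hbar\le\hbar_J$, for some $J$. For $\hbar>\hbar_J$ we apply Theorem \ref{thm1} with the finitely many constants $K_1,\dots,K_{J-1}$, using $\|D\|_2^2\le\|D\|\|D\|_\X$.
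\end{proof}

If $F$ is Lipschitz and $F'$ has bounded variation, we may take $F_j=F$. This gives Remark \ref{rem} $(i)$.

\section{Unstable monotone states}

For $V\in Y$, let $e^{\rm r}(\hbar,V)$ be the $k$-th min-max value of $\hat H_{U+V}$ on radial functions. Let $e^{\rm c}(\hbar,V)$ be the lowest one in the sector of angular momentum $\ell$. They correspond to radial and circular orbits.

\begin{lemma}[Level crossing]\label{cross}
There is $b>0$ such that, for all large $k$, there are $\ell\ge1$ and an interval $I_k=[\hbar_-,\hbar_+]$ with $0<\hbar_-<\hbar_+=O(1/k)$ and the following property. If $\|V\|_{L^\infty}\le b$, then $e^{\rm r},e^{\rm c}\le e_0-2b$ on $I_k$, and
\[
e^{\rm c}-e^{\rm r}\le-b\ \text{ at }\hbar_-,\qquad e^{\rm c}-e^{\rm r}\ge b\ \text{ at }\hbar_+.
\]
\end{lemma}

\begin{proof}
For $-U(0)<E<0$ define the continuous, strictly increasing functions
\[
J(E)=\frac1\pi\int_0^\infty\sqrt{2(E+U)_+}\,dr,\qquad L(E)=\max_{r>0}r\sqrt{2(E+U)_+}.
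\]
Let $\hbar\to0$. If $\hbar k\to J(E)$, the one-dimensional Weyl law gives $e^{\rm r}(\hbar,0)\to E$. If $\hbar\ell\to L(E)$, then $e^{\rm c}(\hbar,0)$ tends to the minimum of the effective potential $L(E)^2/2r^2-U$, which is $E$.

For a harmonic potential, $L=2J$. Since $U\in C^2$ and $\Delta U(0)<0$, it follows that $L/J\to2$ as $E\downarrow-U(0)$.

We claim that $L(E)<2J(E)$ for every $E$. The quotient $-U'/r$ is proportional to the mean density in $B(0,r)$, so it is strictly decreasing. Thus $-U$ is a strictly concave function of $r^2$. Its tangent at a radius where $L(E)$ is attained is a harmonic potential lying above $-U$. This potential has the same value of $L(E)$ and a strictly smaller value of $J(E)$, which proves the claim.

Fix $E_+\in(-U(0),e_0)$ and $\kappa<2$ with $L(E_+)<\kappa J(E_+)<L(e_0)$. Then fix $E_-<E_+$ with $\kappa J(E_-)<L(E_-)$. Put $\ell=\lfloor\kappa k\rfloor$ and $\hbar_\pm=J(E_\pm)/k$. As $k\to\infty$, $e^{\rm r}(\hbar_\pm,0)\to E_\pm$. The level $e^{\rm c}(\hbar_+,0)$ has a limit in $(E_+,e_0)$, and $e^{\rm c}(\hbar_-,0)$ has a limit below $E_-$. Both levels are non-decreasing in $\hbar$ and $1$-Lipschitz in $V$, so the lemma holds with $b$ small.
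\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2} $(iii)$]
\emph{Step 1: construction.} Take $r_j\le b$ and $F_j$ as in the proof of $(ii)$, with $F_j=F$ if $F$ is Lipschitz. Fix $j$, and fix $k$ with $\hbar_+\le\eta(r_j)$. Let $\phi$ and $\psi$ be real normalized eigenfunctions for $e^{\rm r}$ and $e^{\rm c}$, the latter with a fixed real spherical harmonic. Up to sign, they are unique and depend continuously on $(V,\hbar)$. Their radial factors have isolated zeros, so $\phi\psi\not\equiv0$. Hence
\[
\Lambda_j=\min_{\mathcal K_{r_j}\times I_k}h\big\|\tfrac1{|x|}*(\phi\psi)\big\|_*^2>0.
\]
Let $\chi(y)=\min\{1,(1-y)_+\}$. For $\epsilon>0$ put $\alpha=\epsilon\Lambda_j$ and
\[
\tilde F(e)=F_j(e)+\epsilon\,\chi\Big(\frac{e-e^{\rm r}(\hbar,V)-V(0)}\alpha\Big).
\]
For small $\epsilon$ we have $\alpha<b$, and $\tilde F$ is an $\eta(r_j)$-approximation. The added term has size $\epsilon$ and Lipschitz constant $1/\Lambda_j$. So we may also require its $C^{0,s}$ norm to be at most $1/j$ for all $s\le1-1/j$.

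Let $\pi$ be the nearest point projection onto $I_k$. By Lemma \ref{invariant} and Schauder's theorem, the map
\[
(V,\hbar)\mapsto\big(S[V,\tilde F,\hbar],\ \pi(\hbar-e^{\rm c}+e^{\rm r}+\alpha)\big)
\]
has a fixed point in $\mathcal K_{r_j}\times I_k$. By Lemma \ref{cross}, $\hbar$ is not an endpoint of $I_k$, so $e^{\rm c}-e^{\rm r}=\alpha$. We obtain a radial monotone steady state $\Q_\hbar'$ in which the occupation of $\phi$ exceeds that of $\psi$ by at least $\epsilon$. As $j\to\infty$, these states converge to $\Op[\Q]$ by Lemma \ref{strong}, and their profiles converge as stated.

\emph{Step 2: linear instability.} Now $j$ and $\hbar$ are fixed. Let $\hat H=\hat H_{U+V}$. List its eigenvalues $e_i<e_0/2$, with real eigenfunctions $\phi_i$ that include $\phi$ and $\psi$, and write $\Q_\hbar'=\sum\lambda_i|\phi_i\rangle\langle\phi_i|$. For $\sigma>0$ let $k_\sigma(y)=y/(y^2+\hbar^2\sigma^2)$. Define $\mathcal M_\sigma$ on real $\dot H^1$ by
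\[
\langle W',\mathcal M_\sigma W\rangle_*=2h\sum_i\lambda_i\langle W'\phi_i,k_\sigma(\hat H-e_i)W\phi_i\rangle.
\]
This operator is self-adjoint, and it is compact because $W\mapsto W\phi_i$ is compact from $\dot H^1$ to $L^2$. It is norm continuous in $\sigma$ and tends to zero as $\sigma\to\infty$.

The spectrum of $\hat H$ in $[e_0/2,\infty)$ contributes non-negatively to the quadratic form. Since $k_\sigma$ is odd,
\[
\langle W,\mathcal M_\sigma W\rangle_*\ge2h\sum_{e_i<e_l}(\lambda_i-\lambda_l)k_\sigma(e_l-e_i)\Big(\int W\phi_i\phi_l\Big)^2.
\]
All terms are non-negative, by monotonicity. Keep only the pair $(\phi,\psi)$ and take $W=|x|^{-1}*(\phi\psi)$. This shows that the top eigenvalue of $\mathcal M_\sigma$ is at least $2\epsilon\Lambda_jk_\sigma(\alpha)$, which tends to $2$ as $\sigma\to0$. Hence $\mathcal M_\sigma W=W$ for some $\sigma>0$ and $W\ne0$. Put
\[
u_i=(\hat H-e_i-\mathrm i\hbar\sigma)^{-1}W\phi_i,\qquad D=\sum_i\lambda_i\big(|u_i\rangle\langle\phi_i|+|\phi_i\rangle\langle u_i|\big)\in\X.
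\]
Then $U_D=\mathcal M_\sigma W=W$, and $\mathrm i\hbar\sigma D=[\hat H,D]-[U_D,\Q_\hbar']$. So $\sigma$ is an eigenvalue of the linearized operator $\mathcal L$.

\emph{Step 3: nonlinear instability.} For $\gamma=\Q_\hbar'+D$, equation \eqref{H} reads $\partial_tD=\mathcal LD+\frac{\mathrm i}\hbar[U_D,D]$. The last term is a bounded quadratic map on $\X$. Conjugation by $e^{-\mathrm it\hat H/\hbar}$ is a bounded group on $\X$. The map $D\mapsto[U_D,\Q_\hbar']$ is compact, because for bounded $D$ the functions $U_D\phi_i$ are bounded in $H^2$ and decay uniformly.

A compact perturbation does not change the essential growth bound of a semigroup, and a growth bound exceeding the essential one is the real part of an eigenvalue \cite[Section IV.2]{EN}. So the growth bound $\varkappa\ge\sigma$ of $e^{t\mathcal L}$ equals $\operatorname{Re}\sigma_0$, for an eigenvalue $\sigma_0$ with eigenvector $D_0$ in the complexification of $\X$. We may assume $\operatorname{Re}D_0\ne0$. Since $\|e^{t\mathcal L}\|\lesssim e^{3\varkappa t/2}$ for $t\ge0$, the contraction principle solves
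\[
D(t)=\operatorname{Re}(e^{\sigma_0t}D_0)+\frac{\mathrm i}\hbar\int_{-\infty}^te^{(t-s)\mathcal L}[U_{D(s)},D(s)]\,ds
\]
near $t=-\infty$, with the integral of size $O(e^{2\varkappa t})$.

The solution $\gamma(t)=\Q_\hbar'+D(t)$ is non-constant and tends to $\Q_\hbar'$ as $t\to-\infty$. It is isospectral, hence non-negative. Translates of $\Q_\hbar'$ are stationary, so by uniqueness $\gamma(t)$ is not one of them. Since the translates form a closed subset of $\X$, the state $\Q_\hbar'$ is not orbitally stable.
\end{proof}

\section{Proof of Theorem \ref{thm3}}

Let $\mathbf E=\frac MN\mathbf H$, and let $\mathbf T$ be its kinetic part. Every operator that commutes with permutations preserves $\mathcal P_\delta$. In this section $o(1)$ refers to $\hbar,\delta\to0$ and $N\to\infty$, and is uniform over normalized $\Psi\in\mathcal P_\delta\cap H^1$. We write $\langle\cdot\rangle$ for expectations in $\Psi$.

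\subsection{Reduction to one particle}

\begin{lemma}[Generalized Pauli principle]\label{pauli}
Let $I\subsetneq\{1,\dots,N\}$. Condition $\Psi$ on the positions $x_i$, or on the points $(q_i,p_i)$, for $i\in I$. Let $\varrho_i$, $i\notin I$, be the one-particle marginals of the normalized conditional wave function. Then $\gamma_I=\frac M{Nh}\sum_{i\notin I}\varrho_i$ is almost surely $\delta$-admissible, and $\Ex\T(\gamma_I)\le\langle\mathbf T\rangle$.
\end{lemma}

\begin{proof}
By Schur--Weyl duality, the one-particle unitary group acts on $\mathcal H_{\mathbf n}$ by a multiple of the representation with highest weight $\mathbf n$. All weights of this representation are majorized by $\mathbf n$. So for a projection $\Pi$ of rank $k$, we have $\sum_{i=1}^N\Pi_i\le n_1+\dots+n_k$ on $\mathcal H_{\mathbf n}$.

The operator $\sum_{i\notin I}\Pi_i$ commutes with $\sum_i\Pi_i$ and is smaller. Its spectral projection onto $(\frac NM\mathfrak m_\delta(hk),\infty)$ therefore annihilates $\Psi$. This projection acts only on the particles outside $I$, so it annihilates almost every conditional wave function. Letting $\Pi$ run through a countable dense set proves admissibility. Averaging $\varrho_i$ gives the marginal of $\Psi$, which proves the last claim.
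\end{proof}

\begin{lemma}\label{reduce}
We have $\langle\mathbf E\rangle\ge\frac12\langle\mathbf T\rangle-C$. Moreover, there is a random $f\in\mathcal A_\delta$ such that
\[
\Ex\E(f)\le\langle\mathbf E\rangle+o(1)(1+\langle\mathbf T\rangle),\qquad\Ex\D(f)=\Ex\D(\mu_{q,p})+o(1),
\]
and $\Ex\zeta(\D(\rho_f))=\langle\zeta(\D(\mu_x))\rangle+o(1)$ for every fixed Lipschitz function $\zeta$.
\end{lemma}

\begin{proof}
For $a>0$ let $W_a=\Ga_a*|x|^{-1}$. By scaling, $\||x|^{-1}-W_a\|_{L^{5/2}}=Ca^{1/10}$. Condition on $x_j$, use Lemma \ref{pauli} and \eqref{LT}, and average over $j$. This gives
\begin{equation}\label{short}
\frac{M^2}{N^2}\sum_{i<j}\big\langle(|\cdot|^{-1}-W_a)(x_i-x_j)\big\rangle\lesssim a^{1/10}\langle\mathbf T\rangle^{3/5}.
\end{equation}
The case $a=1$ proves the first claim.

Let $I$ be a uniformly random set of $\lceil\sqrt N\rceil$ indices, independent of the points $(q_i,p_i)$. Let $\mathcal F$ be the $\sigma$-algebra generated by $I$ and $(q_i,p_i)_{i\in I}$, and put $f=\Hu[\gamma_I]$. Then $f\in\mathcal A_\delta$ by Lemmas \ref{pauli} and \ref{adm}. Also, $f$ is the conditional expectation of $\frac MN\sum_{i\notin I}\delta_{(q_i,p_i)}$ given $\mathcal F$.

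Let $k$ be a bounded continuous map from $\R^6$ to a Hilbert space, and let $Z=\int k\,d\mu_{q,p}$. The sample mean $\frac M{|I|}\sum_{i\in I}k(q_i,p_i)$ is $\mathcal F$-measurable, and it approximates $Z$ with mean square error at most $M^2\sup\|k\|^2/|I|$. The conditional expectation $\Ex(Z|\mathcal F)$ does at least as well. It differs from $\int kf$ by at most $M\sup\|k\|\,|I|/N$. Hence
\begin{equation}\label{sample}
\Ex\Big\|\int k\,d\mu_{q,p}-\int kf\Big\|\lesssim N^{-1/4}\sup\|k\|.
\end{equation}

The points $q_i$ have the joint law of the $x_i$ plus independent Gaussians of covariance $\frac\hbar2I$. So the claims about $\D$ follow from \eqref{sample}, with $k$ given by the translates of $\Ga_1$ in $L^2(\R^6)$ and in $L^2(\R^3)$.

Next take $k(q,p)=W_{a/2}(\cdot-q)\in\dot H^1$, for which $\langle k(q,p),k(q',p')\rangle_*=W_a(q-q')$. Then $\|k\|_*^2=Ca^{-1/2}$ and $\|\int kf\|_*\le\|U_f\|_*$. By \eqref{sample},
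\[
\frac{M^2}{N^2}\sum_{i<j}\langle W_{a+\hbar}(x_i-x_j)\rangle=\frac{M^2}{N^2}\sum_{i<j}\Ex W_a(q_i-q_j)\le\tfrac12\Ex\|Z\|_*^2\le\tfrac12\Ex\|U_f\|_*^2+\frac C{a^{1/2}N^{1/4}}.
\]
Choose $a=N^{-1/4}$. Together with \eqref{short} for $a+\hbar$ and the bound $\Ex\T(f)\le\langle\mathbf T\rangle+\frac34M\hbar$, this proves the energy estimate.
\end{proof}

\subsection{The energy barrier}
Let $r_0$ be as in Proposition \ref{local}. Fix a Lipschitz function $\zeta\ge0$ that vanishes on $[0,r_0/2]$ and equals a large constant on $[r_0,\infty)$. Let $\mathbf D$ denote multiplication by $\D(\mu_x)$, and define on $\mathcal P_\delta$
\[
\mathbf E'=\mathbf E-\E(\Q)+\zeta(\mathbf D).
\]

\begin{proposition}\label{barrier}
For every $\epsilon>0$ there is $c_\epsilon\in(0,1]$ such that
\[
\langle\mathbf E'\rangle\ge c_\epsilon\big(\Ex\D(\mu_{q,p})+\langle\mathbf D\rangle-\epsilon\big)-o(1).
\]
In particular $\mathbf E'\ge-o(1)$.
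\end{proposition}

\begin{proof}
We claim that, uniformly in $f\in\mathcal A_\delta$,
\[
\E(f)-\E(\Q)+\zeta(\D(\rho_f))\ge c_\epsilon\big(\D(f)+\D(\rho_f)-\epsilon\big)-o(1).
\]
The sum $\D(f)+\D(\rho_f)$ is bounded on $\mathcal A_1$. If $\D(\rho_f)\ge r_0$, the claim therefore follows from \eqref{Adelta} and the choice of $\zeta$. If $\D(\rho_f)\le r_0$, Proposition \ref{local} shows that $\E(f)\ge\E(\Q)-o(1)$. It also shows that, for small $\delta$, $\E(f)-\E(\Q)$ has a positive lower bound when $\D(f)+\D(\rho_f)\ge\epsilon$. This proves the claim.

If $\langle\mathbf T\rangle$ is below a large constant, the proposition follows by applying the claim to the random $f$ of Lemma \ref{reduce}. Otherwise it follows from $\langle\mathbf E\rangle\ge\frac12\langle\mathbf T\rangle-C$.
\end{proof}

\begin{lemma}[Tunnelling estimate]\label{tunnel}
There are $b,c>0$ such that $\mathbf P=\one(\mathbf E'\le b)$ satisfies $\|\zeta(\mathbf D)\mathbf P\|\lesssim e^{-2cN/\hbar}$ on $\mathcal P_\delta$, for small $\hbar,\delta$ and large $N$.
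\end{lemma}

\begin{proof}
Take $\epsilon=r_0/8$, $b=c_\epsilon r_0/32$ and $\mathbf B=c_\epsilon(r_0/4-\mathbf D)_+$. Proposition \ref{barrier} gives $\mathbf E'+\mathbf B\ge3b$. Let
\[
\vartheta=\theta\frac N\hbar\Big(\min\{\mathbf D,\tfrac{r_0}2\}-\tfrac{r_0}4\Big)_+.
\]
The function $\D(\mu_x)$ is symmetric and $\frac CN$-Lipschitz in each $x_i$. So for a small fixed $\theta>0$ we have $\frac{M\hbar^2}{2N}\sum_i|\nabla_i\vartheta|^2\le C\theta^2\le b$. The real part of the form of $e^\vartheta(\mathbf E'+\mathbf B)e^{-\vartheta}$ is then at least $2b$, and
\[
\|e^\vartheta e^{-s(\mathbf E'+\mathbf B)}e^{-\vartheta}\|\le e^{-2bs}\qquad(s\ge0).
\]
Integrating the derivative of $e^{-s(\mathbf E'+\mathbf B)}e^{s\mathbf E'}\mathbf P$ gives
\[
\mathbf P=\int_0^\infty e^{-s(\mathbf E'+\mathbf B)}\,\mathbf B\,e^{s\mathbf E'}\mathbf P\,ds.
\]
Since $e^\vartheta\mathbf B=\mathbf B$ and $\|e^{s\mathbf E'}\mathbf P\|\le e^{bs}$, we obtain $\|e^\vartheta\mathbf P\|\le\|\mathbf B\|/b$. On the support of $\zeta(\mathbf D)$ we have $\vartheta=\theta r_0N/(4\hbar)$. The lemma follows with $c=\theta r_0/8$.
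\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3} $(i)$]
The hypotheses give $\Tr(\mathbf E'\Gamma(0))\to0$. Since $\mathbf E'\ge-o(1)$, it follows that $\Tr((1-\mathbf P)\Gamma(0))\to0$. Let $\tau=Nt/(M\hbar)$. By Duhamel's formula and Lemma \ref{tunnel},
\[
\big\|\big(e^{-i\tau(\mathbf E-\E(\Q))}-e^{-i\tau\mathbf E'}\big)\mathbf P\big\|\le|\tau|\,\|\zeta(\mathbf D)\mathbf P\|\to0
\]
uniformly for $|t|\le e^{cN/\hbar}$. On this interval, $\Gamma(t)$ is therefore $o(1)$-close in trace norm to $\Gamma'(t)=e^{-i\tau\mathbf E'}\Gamma(0)e^{i\tau\mathbf E'}$.

The state $\Gamma'(t)$ is supported in $\mathcal P_\delta$, and $\Tr(\mathbf E'\Gamma'(t))=\Tr(\mathbf E'\Gamma(0))\to0$. Proposition \ref{barrier} extends to mixed states by linearity, so $\sup_t\Ex_{\Gamma'(t)}\D(\mu_{q,p})\to0$. Since $\D(\mu_{q,p})$ is bounded, the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3} $(ii)$]
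Let $\alpha_1\ge\alpha_2\ge\cdots$ be the eigenvalues of $\gamma/\Tr\gamma$. Give each partition $\mathbf n$ the probability that $\Gamma(0)$ assigns to $\mathcal H_{\mathbf n}$. O'Donnell and Wright \cite[Theorem 1.7]{OW} proved that, for every $k$,
\begin{equation}\label{OW}
\Ex\sum_{j\le k}\Big|\frac{n_j}N-\alpha_j\Big|\le\frac{5k}{\sqrt N}.
\end{equation}
By Lemmas \ref{strong} and \ref{adm}, $M(\alpha_1+\dots+\alpha_k)\le\mathfrak m(hk)+o(1)$ uniformly in $k$. Also $M\alpha_1\le h(\|\Q\|_{L^\infty}+o(1))$.

The rank of $\gamma$ is $O(1/h)$, and it bounds the number of parts of $\mathbf n$. By assumption $N^{-1/2}=o(h)$. We apply \eqref{OW} with $k=1$ and with $k=\operatorname{rank}\gamma$. With probability tending to one, this gives $\frac MNn_1\le Kh$ and $\sum_j|n_j/N-\alpha_j|=o(1)$. So $\Gamma(0)$ assigns probability $1-o(1)$ to $\mathcal P_\delta$, for a suitable $\delta\to0$.

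The projection onto $\mathcal P_\delta$ commutes with $\Gamma(0)$ and with $\mathbf E$. Restricting $\Gamma(0)$ to $\mathcal P_\delta$ and normalizing changes it by $o(1)$ in trace norm. This changes the mean of $\mathbf E$ by $o(1)$, because $\Tr(\mathbf E\Gamma(0)\mathbf E)\lesssim1$. Indeed, by \eqref{P}, each one-particle kinetic energy and each $|x_i-x_j|^{-1}$ has a bounded second moment.

Finally, $\Tr(\mathbf E\Gamma(0))\to\E(\Q)$ by Lemma \ref{strong} and \eqref{P}, and $\Ex_{\Gamma(0)}\D(\mu_x)\to0$ by the law of large numbers. So part $(i)$ applies to the restricted state. The flow preserves trace distance, and the conclusion passes to $\Gamma(t)$.
\end{proof}

\end{document}
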